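\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{a4wide}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{facts}[thm]{Facts}
\newtheorem{qus}[thm]{Questions}
\numberwithin{equation}{section}
\newcommand{\E}{\mathop{\mathbb E}}

\begin{document}

\title{The compact approximation property does not pass to preduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the duality problem for the compact approximation property (C.A.P.) in the negative. We prove that (i) some closed subspace $X\subset c_0$ fails the C.A.P., although $X^*$ has the bounded C.A.P., and even the metric C.A.P. after a renorming of $X$; (ii) the set of $n\ge 0$ for which the $n$th dual of a Banach space fails the C.A.P. can be any set that contains $n+2$ whenever it contains $n\ge1$, and no other set occurs; (iii) some separable dual space has the C.A.P. but not the bounded C.A.P. Thus both of Grothendieck's theorems on the approximation property of dual spaces become false when finite-rank operators are replaced by compact ones.
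\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For Banach spaces $X$ and $Y$ we write
\[
\mathcal F(X,Y)\subset\mathcal A(X,Y)\subset\mathcal K(X,Y)\subset\mathcal L(X,Y)
\]
for the finite-rank, approximable, compact and bounded operators, with the usual abbreviations when $X=Y$. The space $X$ has the approximation property (A.P.) if its identity operator is a limit of finite-rank operators, uniformly on compact sets. It has the compact approximation property (C.A.P.) if the identity is such a limit of compact operators. These properties can differ only if the compact-by-approximable algebra $\mathfrak A_X=\mathcal K(X)/\mathcal A(X)$ is non-zero, and Willis \cite{W} showed that they do differ. Tylli and Wirzenius \cite{TW1,TW2} studied the size and the closed ideals of $\mathfrak A_X$. One of their sources of ideals is the failure of the A.P. to pass from $X$ to $X^*$. This paper concerns the passage from $X^*$ to $X$.

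\smallskip

Two theorems of Grothendieck govern the A.P. of dual spaces, see \cite[Theorems 1.e.7 and 1.e.15]{LT}. If $X^*$ has the A.P., then so does $X$. If in addition $X^*$ is separable, then the approximating operators on $X^*$ can be taken to be contractions. The \textit{duality problem} for the C.A.P., which is Problem 8.5 in Casazza's survey \cite{C}, asks for the analogue of the first theorem:
\[
\textit{if $X^*$ has the C.A.P., must $X$ have the C.A.P.?}
\]
Taking adjoints embeds $\mathfrak A_X$ into $\mathfrak A_{X^*}$, see \cite[Proposition 4.1]{TW1}. The difficulty is that this map need not be onto, so compact operators on $X^*$ may have no counterparts on $X$. Both theorems hold for the C.A.P. if $X$ is reflexive, and more generally if the approximating operators on $X^*$ can be chosen to be adjoints, see \cite{CJ,GS1,GW,CK}. Gr{\o}nb{\ae}k and Willis \cite{GW} showed that such a choice is not always possible, but the predual in their example has the A.P. To the best of our knowledge the compact versions of both theorems have remained open. We show that both are false.

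\smallskip

In Section \ref{trace} we combine the Enflo--Davie construction \cite{E,Da} with Willis's translation argument. This gives spaces $W$ such that $W$ and $W^*$ have the metric C.A.P., together with an explicit trace that obstructs the A.P. of $W$.

Section \ref{preduals} contains the counterexamples. Theorem \ref{czero} provides a closed subspace of $c_0$ which fails the C.A.P. and whose dual has the bounded C.A.P. The counterexample in Theorem \ref{james} is a separable bidual. In Theorem \ref{pull} all the duals $X^*,X^{**},\ldots$ have the bounded C.A.P. Each example is an extension $0\to A\to X\to W\to0$ whose dual sequence splits. Thus $X^*$ is isomorphic to $A^*\oplus W^*$, whichever such extension is taken. The two familiar extremes have the C.A.P.: the direct sum $A\oplus W$, and the James--Lindenstrauss extension, which has a basis. Our extensions lie in between. The trace lifts to $X$, but no compact operator on $W$ with non-zero trace does.

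In Section \ref{higher} we determine exactly which sets of duals of a Banach space can fail the C.A.P. (Theorem \ref{pattern}). We also find a separable dual space with the C.A.P. but without the bounded C.A.P. (Theorem \ref{unbounded}). A recent preprint of Ma \cite{M} presents a dual space with the A.P. but without the bounded A.P.; such a dual is necessarily non-separable. Section \ref{quest} contains a positive result, as well as consequences for the three-space problem and for approximate identities.

\medskip

\textit{Preliminaries.} If the approximating operators can be chosen of norm at most $\lambda$, for a fixed $\lambda$, one speaks of the bounded properties B.A.P. and B.C.A.P. with constant $\lambda$. The metric properties correspond to $\lambda=1$. The C.A.P. and the B.C.A.P. pass to complemented subspaces and to finite direct sums. We write $X\approx Y$ for isomorphic spaces and $X^{(n)}$ for the $n$th dual, where $X^{(0)}=X$. The letter $C$ denotes constants that may change from line to line.

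The scalars are complex. Our examples are also examples over $\mathbb R$, since the complex-linear part $x\mapsto\frac12(Tx-iT(ix))$ of a real-linear compact approximation $T$ of the identity is again such an approximation.

Let $A\subset X$ be a closed subspace. An \textit{extension operator} is a bounded linear map $\Theta:A^*\to X^*$ such that $(\Theta a^*)|_A=a^*$ for all $a^*\in A^*$. We list the standard results that will be used repeatedly.

\begin{facts}\label{facts}
(i) If $X^*$ or $Y$ has the A.P., then $\mathcal K(X,Y)=\mathcal A(X,Y)$.

(ii) A separable dual space with the A.P. has the metric A.P. If $X^*$ has the B.A.P., then so does $X$, with the same constant.

(iii) (James--Lindenstrauss) For every separable space $U$ there is a space $Z$ such that $Z^{**}$ has a basis and $Z^{**}/Z\approx U$.

(iv) If $A\subset X$ admits an extension operator, then $X^*\approx A^*\oplus(X/A)^*$. This applies to $Z\subset Z^{**}$ for every Banach space $Z$, so that
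\begin{equation}\label{duals}
Z^{(n+2)}\approx Z^{(n)}\oplus(Z^{**}/Z)^{(n)},\qquad n\ge1.
\end{equation}

(v) Let $q:Z^{**}\to Z^{**}/Z$ be the quotient map. On every finite-dimensional subspace $F\subset Z^{**}/Z$ the map $q$ has a linear right inverse of norm at most $12$.
\end{facts}

For (i)--(iii) see \cite[Theorems 1.e.4, 1.e.5, 1.e.15 and 1.d.3]{LT}, \cite[Section 3]{C} and \cite{L}. Part (iv) is immediate. For (v), lift a finite $\frac12$-net of the unit ball of $F$ to vectors of norm at most $2$, and let $\widehat F$ be their span. Every $y\in F$ then has a preimage in $\widehat F$ of norm at most $4\|y\|$. By local reflexivity there is $R:\widehat F\to Z$ with $\|R\|\le2$ which fixes $\widehat F\cap Z$. The map $qz\mapsto z-Rz$, for $z\in\widehat F$, is the required right inverse.

\section{A trace on spaces with the metric compact approximation property}\label{trace}

We begin with Davie's estimates \cite{Da}, see also \cite[Section 2.d]{LT}, and include the short proof. For $n\ge0$ let $G_n=\mathbb Z_3\times\mathbb Z_{2^n}$. We regard these groups as disjoint sets, and $\E_{g\in G_n}$ denotes the average over $G_n$.

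\begin{lma}\label{davie}
The characters of $G_n$ can be listed as $\sigma^n_j$ ($1\le j\le2^n$) and $\tau^n_j$ ($1\le j\le2^{n+1}$), and signs $\varepsilon^n_j$ can be chosen, so that for $n\ge1$, $g\in G_{n-1}$ and $h\in G_n$ both
\[
\Big|2\sum_{j=1}^{2^n}\sigma^n_j(h)-\sum_{j=1}^{2^{n+1}}\tau^n_j(h)\Big|
\quad\textrm{and}\quad
\Big|\sum_{j=1}^{2^n}\varepsilon^n_j\,\overline{\tau^{n-1}_j(g)}\,\sigma^n_j(h)\Big|
\]
are at most $C\sqrt n\,2^{n/2}$.
\end{lma}

\begin{proof}
Each character of $\mathbb Z_{2^n}$ has three extensions to $G_n$. Choose one of them uniformly at random to be a $\sigma^n_j$, independently for the different characters, and let the other two be among the $\tau^n_j$. The first expression is then the modulus of a sum of $2^n$ independent mean-zero variables bounded by $4$. Once the characters are fixed, the same holds for the second expression with independent random signs. Hoeffding's inequality and a union bound over at most $9\cdot4^n$ points give both estimates.
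\end{proof}

Consider sequences $(f_n)_{n\ge0}$ with $f_n\in C(G_n)$. We call $f_n$ the entry at \textit{level} $n$, and $\|\cdot\|_\infty$ is the supremum norm on $\bigcup_nG_n$. For $n\ge1$ and $1\le j\le2^n$, let $e^n_j$ have the entry $\tau^{n-1}_j$ at level $n-1$, the entry $\varepsilon^n_j\sigma^n_j$ at level $n$, and zeros elsewhere. These vectors are linearly independent. Let $E_n$ be the span of the $e^n_j$ for fixed $n$, and let $E$ be the algebraic direct sum of the spaces $E_n$. For $n\ge0$ and $g\in G_n$ put
\begin{equation}\label{phi}
\varphi_g=2^{-n-1}\sum_{j=1}^{2^{n+1}}\overline{\tau^n_j(g)}\,e^{n+1}_j
\;-\;2^{-n}\sum_{j=1}^{2^n}\varepsilon^n_j\,\overline{\sigma^n_j(g)}\,e^n_j ,
\end{equation}
where the second term is omitted for $n=0$.

The vector $\varphi_g$ is supported on the levels $n-1$, $n$ and $n+1$. For $n\ge1$ its value at $h\in G_n$ is $2^{-n-1}(\sum_j\tau^n_j-2\sum_j\sigma^n_j)(h-g)$. Its values on the two adjacent levels are controlled by the second estimate of Lemma \ref{davie}. Hence
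\begin{equation}\label{phisup}
\|\varphi_g\|_\infty\le C\sqrt{n+1}\,2^{-n/2},\qquad g\in G_n.
\end{equation}

\smallskip

Following the idea of Willis \cite{W}, we next add a continuous parameter along which the norm becomes weaker. Two versions are needed.

\begin{itemize}
\item[(R)] $\mathcal H=L^2(0,1)$, and direct sums over the levels are $\ell^2$-sums.
\item[(C)] $\mathcal H$ is the little H\"older space of functions $h$ on $[0,1]$ such that $h(0)=0$ and $|h(s)-h(t)|=o(|s-t|^{1/2})$ uniformly. Its norm is $\sup_{s\ne t}|h(s)-h(t)|/|s-t|^{1/2}$, and direct sums over the levels are $c_0$-sums.
\end{itemize}

In case (C) the normalised Faber--Schauder system is a basis of $\mathcal H$ equivalent to the unit vector basis of $c_0$, by Ciesielski's theorem \cite{Ci}. In particular, the Lipschitz functions in $\mathcal H$ are dense, and the point evaluations span a dense subspace of $\mathcal H^*$.

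Let $\mathcal H_n$ be the corresponding space of $C(G_n)$-valued functions, and put
\[
\omega_n(t)=2^{n(1-t)/20},\qquad 0\le t\le1.
\]
Let $V$ consist of the sequences $f=(f_n)_{n\ge0}$, with $f_n\in\mathcal H_n$, for which $(\|\omega_nf_n\|_{\mathcal H_n})_{n\ge0}$ belongs to $\ell^2$ in case (R) and to $c_0$ in case (C). The norm of $f$ is the norm of this scalar sequence. Let $P_n$ be the contractive projection onto the levels $0,\ldots,n$, and put $V_n=P_nV$. Define
\[
W=\overline{\operatorname{span}}\,\{he:\ h\in\mathcal H,\ e\in E\}\subset V,
\]
and let $Q:V\to V/W$ be the quotient map. By definition $\bigcup_n(W\cap V_n)$ is dense in $W$.

\begin{prop}\label{willis}
(i) In case (R) the space $V$ is separable and reflexive, and $V_n\approx\ell^2$. In case (C) one has $V\approx V_n\approx c_0$.

(ii) In both cases $W$ and $W^*$ have the metric C.A.P.
\end{prop}

\begin{proof}
(i) The map $(f_n)\mapsto(\omega_nf_n)$ is an isometry from $V$ onto the direct sum of the spaces $\mathcal H_n$. In case (R) each $\mathcal H_n\approx\ell^2$. In case (C) each $\mathcal H_n$ is isometric to a finite $\ell^\infty$-sum of copies of $\mathcal H$.

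\smallskip

(ii) Let $R_u$ be translation to the right by $u\ge0$, where functions are extended by zero to the negative axis. It is a contraction on $\mathcal H_n$. Both $R_u$ and $R_u^*$ tend strongly to the identity as $u\to0$. In case (C) this is checked on Lipschitz functions and on point evaluations, respectively.

For $0<r<1$ let $T_r$ act on each level of $V$ by $r^{-1}\int_0^rR_u\,du$. The isometry from part (i) transforms $T_r$ into the diagonal operator with entries
\[
T_{r,n}=\frac1r\int_0^r2^{-nu/20}R_u\,du\in\mathcal L(\mathcal H_n).
\]
Here $\|T_{r,n}\|\le1$, and $\|T_{r,n}\|\to0$ as $n\to\infty$ for fixed $r$. Each $T_{r,n}$ is convolution with a function of bounded variation, and is therefore compact. Indeed, in case (R) its kernel is square integrable. In case (C) it maps the unit ball to a set of uniformly Lipschitz functions, which is relatively compact in $\mathcal H_n$. Thus $T_r$ is a compact contraction on $V$.

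Finitely supported sequences are dense in $V$ and in $V^*$. Hence $T_r$ and $T_r^*$ tend strongly to the identity as $r\to0$. Since $T_r$ acts in the same way on all levels, $T_rW\subset W$. The restrictions $T_r|_W$ and their adjoints on $W^*=V^*/W^\perp$ give the claim.
\end{proof}

From now on we identify $e\in E$ with the element $t\mapsto2te$ of $W$, so that $E\subset W$. The function $2t\omega_n(t)$ vanishes at $0$ and has Lipschitz constant at most $C2^{n/10}$. Consequently
\begin{equation}\label{three}
\|e\|_V\le C2^{n/10}\|e\|_\infty
\end{equation}
if $e\in E$ is supported on the levels $n-1,n,n+1$. Together with \eqref{phisup} this yields
\begin{equation}\label{norms}
\|e^n_j\|_V\le C2^{n/10}\qquad\textrm{and}\qquad\|\varphi_g\|_V\le C2^{-3n/10}\quad\textrm{for } g\in G_n.
\end{equation}

For $g\in G_n$ define $\mu_g\in V^*$ by $\mu_g(f)=\int_0^1f_n(t)(g)\,dt$. Since $\omega_n\ge1$, we have $\|\mu_g\|\le1$. For $n\ge1$ put
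\[
\alpha^n_j=\E_{g\in G_{n-1}}\overline{\tau^{n-1}_j(g)}\,\mu_g,\qquad
\beta^n_j=\varepsilon^n_j\E_{g\in G_n}\overline{\sigma^n_j(g)}\,\mu_g.
\]
By the orthogonality of characters, both functionals take the value $\int_0^1h$ at $he^n_j$, and both vanish at $he^m_i$ for $(m,i)\ne(n,j)$. In particular they agree on $W$, and so
\begin{equation}\label{defect}
|(\alpha^n_j-\beta^n_j)(f)|\le2\|Qf\|,\qquad f\in V.
\end{equation}

Let $S:E\to V$ be a linear map such that $\sum_n\max_{g\in G_n}\|S\varphi_g\|<\infty$. We define its \textit{trace} by
\begin{equation}\label{Lambda}
\Lambda(S)=\sum_{n=0}^\infty\ \E_{g\in G_n}\mu_g(S\varphi_g).
\end{equation}
By \eqref{norms} this applies to the restriction of any $S\in\mathcal L(W,V)$, whose trace is also denoted by $\Lambda(S)$.

\begin{lma}\label{tracelemma}
(i) The inclusion map $E\to V$ has trace $1$.

(ii) If $S(E)\subset V_N$, then
\[
|\Lambda(S)|\le2\sum_{n=1}^{N+1}\max_j\|QSe^n_j\|.
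\]

(iii) Let $w\in W$, and let $\psi$ be a linear functional on $E$ with $\sum_n\max_{g\in G_n}|\psi(\varphi_g)|<\infty$. Then the map $\psi\otimes w:e\mapsto\psi(e)w$ has trace $0$.
\end{lma}

\begin{proof}
Put $b_0=0$, and for $n\ge1$ let
\[
a_n=2^{-n}\sum_j\alpha^n_j(Se^n_j),\qquad b_n=2^{-n}\sum_j\beta^n_j(Se^n_j).
\]
By \eqref{phi} the $n$th term of \eqref{Lambda} equals $a_{n+1}-b_n$. For the inclusion map $a_n=b_n=1$ for all $n\ge1$, which gives (i).

If $S(E)\subset V_N$, then the terms of \eqref{Lambda} with $n>N$ vanish, and so does $b_{N+1}$. Therefore $\Lambda(S)=\sum_{n=1}^{N+1}(a_n-b_n)$, and (ii) follows from \eqref{defect}.

Finally, $\Lambda(\psi\otimes w)$ is continuous in $w$. By (ii) it vanishes for $w$ in the dense subspace $\bigcup_N(W\cap V_N)$ of $W$.
\end{proof}

\section{Preduals that fail the compact approximation property}\label{preduals}

The trace $\Lambda$ shows that $W$ fails the A.P. It does not obstruct the C.A.P., because $\Lambda(T_r|_W)\to1$ as $r\to0$. The following criterion turns it into an obstruction to the C.A.P. on suitable extensions of $W$.

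\begin{prop}\label{criterion}
Let $X$ be a Banach space and $\pi:X\to W$ a bounded surjection with kernel $A$. Suppose that the following conditions hold.
\begin{itemize}
\item[(a)] $A^*$ has the A.P., and there is an extension operator $\Theta:A^*\to X^*$.
\item[(b)] There is a linear map $L:E\to X$, not necessarily bounded, such that $\pi Le=e$ for $e\in E$ and $\|L\varphi_g\|\le C2^{-n/10}$ for $n\ge0$ and $g\in G_n$.
\item[(c)] $\Lambda(\pi K)=0$ for every $K\in\mathcal K(W,X)$.
\end{itemize}
Then $X$ fails the C.A.P.
\end{prop}

\begin{proof}
Put $\Phi(T)=\Lambda(\pi TL)$ for $T\in\mathcal L(X)$. By (b) the set
\[
D=\{0\}\cup\{2^{n/20}L\varphi_g:\ n\ge0,\ g\in G_n\}
\]
is compact, and
\begin{equation}\label{cont}
|\Phi(T)|\le C\sup_{x\in D}\|Tx\|,\qquad T\in\mathcal L(X).
\end{equation}
Parts (i) and (iii) of Lemma \ref{tracelemma} show that $\Phi(I_X)=1$ and that $\Phi$ vanishes on rank-one operators. By continuity it vanishes on $\mathcal A(X)$.

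\smallskip

\textit{Claim:} $\Phi$ vanishes on $\mathcal K(X)$.

\smallskip

Let $T\in\mathcal K(X)$. The restriction $T|_A$ is approximable by (a) and Facts \ref{facts}.(i). Its second adjoint is therefore an approximable operator $A^{**}\to X$. Put
\[
F=(T|_A)^{**}\,\Theta^*|_X\in\mathcal A(X).
\]
Since $\Theta^*a=a$ for $a\in A$, the operator $T-F$ vanishes on $A$. Thus $T-F=K\pi$ for some $K\in\mathcal L(W,X)$, and $K$ is compact because $\pi$ is open. Now (b) and (c) give
\[
\Phi(T)=\Phi(K\pi)=\Lambda(\pi K\pi L)=\Lambda(\pi K)=0,
\]
which proves the Claim.

Applying \eqref{cont} to $I_X-T$, we get $\sup_{x\in D}\|x-Tx\|\ge1/C$ for every $T\in\mathcal K(X)$.
\end{proof}

In the first two examples $X$ consists of convergent sequences $(x_n)$ with $x_n\in V_n$, and $\pi$ is the limit map. Spaces of this kind, with the terms in finite-dimensional subspaces of the limit space, are well known, see \cite{Be} and \cite{JO}. We instead allow $x_n$ to lie outside $W$, at a distance of order $2^{-n/5}$. This leaves enough room for condition (b), and the next lemma shows that it still forces (c).

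\begin{lma}\label{penalty}
Let $\pi\in\mathcal L(X,W)$. Suppose that there are operators $\pi_n:X\to V_n$ such that $\|\pi_n\|\le1$, $\|Q\pi_n\|\le2^{-n/5}$, and $\pi_nx\to\pi x$ in $V$ for every $x\in X$. Then $\Lambda(\pi K)=0$ for all $K\in\mathcal L(W,X)$.
\end{lma}

\begin{proof}
By \eqref{norms} and dominated convergence, $\Lambda(\pi_NK)\to\Lambda(\pi K)$ as $N\to\infty$. On the other hand, Lemma \ref{tracelemma}.(ii) and \eqref{norms} give
\[
|\Lambda(\pi_NK)|\le C\|K\|\,2^{-N/5}\sum_{n=1}^{N+1}2^{n/10}\le C\|K\|\,2^{-N/10}.\qedhere
\]
\end{proof}

We can now answer the duality problem.

\begin{thm}\label{czero}
There is a Banach space $X$, isomorphic to a closed subspace of $c_0$, such that $X$ fails the C.A.P. and $X^*$ has the metric C.A.P.
\end{thm}

\begin{proof}
We use case (C). Let $Y_n$ be the space $V_n$ with the equivalent norm
\[
|v|_n=\max\{\|v\|,\ 2^{n/5}\|Qv\|\}.
\]
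Define
\[
X=\{(x_n)_{n\ge0}:\ x_n\in V_n,\ (x_n)\textrm{ converges in }V,\ 2^{n/5}\|Qx_n\|\to0\},
\]
with the norm $\sup_n|x_n|_n$. The map $x\mapsto((x_n),(2^{n/5}Qx_n))$ is an isometry from $X$ onto a closed subspace of $c(V)\oplus_\infty c_0(V/W)$. Here $c(V)\approx c_0$. Moreover, $V/W$ embeds into $c_0$, since every quotient of $c_0$ does so by a theorem of Johnson and Zippin \cite{JZ}. Hence $X$ embeds into $c_0$.

Put $\pi x=\lim_nx_n$. This defines a contraction $X\to W$, because $Qx_n\to0$. A vector $w\in W\cap V_N$ is the image of the sequence $(0,\ldots,0,w,w,\ldots)$, where $w$ first occurs at index $N$, and this sequence has norm $\|w\|$. Such vectors are dense in $W$, so $\pi$ is a quotient map. Its kernel is $A=(\oplus_nY_n)_{c_0}$.

\smallskip

\textit{Claim:} $X^*=A^*\oplus_1W^*$ isometrically.

\smallskip

For $\xi=(\xi_n)\in A^*=(\oplus_nY_n^*)_{\ell^1}$ and $w^*\in W^*$ the functional
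\begin{equation}\label{functional}
x\mapsto\sum_n\xi_n(x_n)+w^*(\pi x)
\end{equation}
has norm at most $\|\xi\|+\|w^*\|$. To see that equality holds, test it on the sequences $(x_0,\ldots,x_N,w,w,\ldots)$, where $|x_n|_n\le1$, $w\in W\cap V_N$ and $\|w\|\le1$, and let $N\to\infty$. The choice $w^*=0$ in \eqref{functional} defines an extension operator $\Theta$. If $x^*\in X^*$, then $x^*-\Theta(x^*|_A)$ factors through $\pi$. So every functional has the form \eqref{functional}, and the Claim follows.

Each $Y_n^*$ is a separable dual space isomorphic to $\ell^1$, and has the metric A.P. by Facts \ref{facts}.(ii). Hence so does $A^*$. By the Claim and Proposition \ref{willis}, the space $X^*$ has the metric C.A.P.

We have also verified condition (a) of Proposition \ref{criterion}. Condition (c) follows from Lemma \ref{penalty} with $\pi_nx=x_n$. For (b) define
\begin{equation}\label{L}
Le=(P_me)_{m\ge0},\qquad e\in E.
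\end{equation}
This sequence is eventually equal to $e\in W$, so $Le\in X$ and $\pi Le=e$. Let $g\in G_n$. Then $P_m\varphi_g=0$ for $m<n-1$ and $P_m\varphi_g=\varphi_g$ for $m>n$. Thus $QP_m\varphi_g=0$ unless $m\in\{n-1,n\}$, and \eqref{norms} gives
\[
\|L\varphi_g\|\le2^{n/5}\|\varphi_g\|_V\le C2^{-n/10}.
\]
Consequently $X$ fails the C.A.P.
\end{proof}

We next replace the supremum norm by a James-type norm, as in Bellenot's $J$-sums \cite{Be}. This makes the counterexample a bidual, which will be essential in Section \ref{higher}.

\begin{thm}\label{james}
There is a Banach space $Y$, all of whose duals are separable, such that
\begin{itemize}
\item[(i)] $Y$ and $Y^*$ have the B.A.P., and $Y^{(n)}$ has the B.C.A.P. for all odd $n$,
\item[(ii)] $Y^{(n)}$ fails the C.A.P. for all even $n\ge2$.
\end{itemize}
\end{thm}

\begin{proof}
We use case (R). For $x=(x_n)_{n\ge0}$ with $x_n\in V_n$, put $x_{-1}=0$ and
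\[
v(x)=\sup\Big(\sum_{i=1}^k\|x_{p_i}-x_{p_{i-1}}\|^2\Big)^{1/2},\qquad
d(x)=\Big(\sum_{n=0}^\infty2^{2n/5}\|Qx_n\|^2\Big)^{1/2}.
\]
The supremum is taken over all finite chains $-1\le p_0<\dots<p_k$. Let $X$ be the Banach space of those $x$ for which $\|x\|=\max\{v(x),d(x)\}$ is finite. Note that $\|x_n\|\le v(x)$.

Let $v_N(x)$ be defined as $v(x)$, but using only chains with $p_0>N$. Then $v_N(x)\to0$ for $x\in X$, since otherwise concatenating chains would give $v(x)=\infty$. Hence $\pi x=\lim_nx_n$ exists, and it belongs to $W$. The sequences $(0,\ldots,0,w,w,\ldots)$ show as before that $\pi:X\to W$ is a quotient map. Let $Y=\ker\pi$.

\smallskip

\textit{Claim:} there is an isomorphism from $Y^{**}$ onto $X$ which fixes $Y$.

\smallskip

Put $S_Nx=(x_0,\ldots,x_N,0,0,\ldots)$. For every sequence $x$ one has
\begin{equation}\label{partial}
\|x\|\le\sup_N\|S_Nx\|\le\sqrt2\,\|x\|.
\end{equation}
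If $x\in Y$, then $d(x-S_Nx)\to0$ and
\[
v(x-S_Nx)^2\le\sup_{n>N}\|x_n\|^2+v_N(x)^2\to0.
\]
Thus the $S_N$ are the partial sum projections of a Schauder decomposition of $Y$, and their ranges are isomorphic to $\ell^2$.

Let $y^1,\ldots,y^m\in Y$ be supported on successive finite intervals $I_1,\ldots,I_m$, and put $y=\sum_ly^l$. Fix a chain $(p_i)$. The squared differences of $y$ with both indices in $I_l$ sum to at most $v(y^l)^2$. We estimate each of the other squared differences by $2\|y_{p_i}\|^2+2\|y_{p_{i-1}}\|^2$. Indices from $I_l$ occur at most twice in these latter terms. Therefore $v(y)^2\le5\sum_lv(y^l)^2$. Since $d(y)^2=\sum_ld(y^l)^2$, we obtain
\[
\|y\|^2\le5\sum_{l=1}^m\|y^l\|^2.
\]
Thus bounded block sequences are weakly null, and the decomposition is shrinking: $S_N^*\to I_{Y^*}$ strongly. As the summands are reflexive, $Y^{**}$ is naturally isomorphic to the space of sequences $x$ with $\sup_N\|S_Nx\|<\infty$. (The proof is the same as for shrinking bases, see \cite[Proposition 1.b.2]{LT}.) By \eqref{partial} this space is $X$, which proves the Claim.

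The range of $S_N^*$ is isomorphic to $\ell^2$, so it has the metric A.P. by Facts \ref{facts}.(ii). It follows that $Y^*$ is separable and has the B.A.P., and hence the same holds for $Y$.

The Claim provides an extension operator $Y^*\to X^*$, so condition (a) of Proposition \ref{criterion} holds. Lemma \ref{penalty} gives (c). Define $L$ by \eqref{L}. For $g\in G_n$ the sequence $L\varphi_g$ changes value at most three times, and only its terms with index $n-1$ or $n$ can lie outside $W$. Hence $\|L\varphi_g\|\le C2^{n/5}\|\varphi_g\|_V$, and (b) follows from \eqref{norms}. We conclude that $Y^{**}\approx X$ fails the C.A.P.

Finally, $Y^{**}/Y\approx W$ is separable and reflexive. By \eqref{duals}, for $k\ge0$,
\[
Y^{(2k+1)}\approx Y^*\oplus(W^*)^k,\qquad Y^{(2k+2)}\approx Y^{**}\oplus W^k,
\]
where the powers denote $k$-fold direct sums. The remaining assertions follow from these formulas and Proposition \ref{willis}.
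\end{proof}

The third example shows that the C.A.P. does not pass from $X^{**}$ to $X$ either.

\begin{thm}\label{pull}
There is a Banach space $X$ that fails the C.A.P., such that $X^{(n)}$ is separable and has the B.C.A.P. for every $n\ge1$.
\end{thm}

\begin{proof}
We use case (R). Define $W'$ in the same way as $W$, but with the weights $2^{-n/5}\omega_n$. The proof of Proposition \ref{willis} is unaffected by this change. So $W'$ is separable and reflexive, and both $W'$ and its dual have the metric C.A.P. The inclusion $J:W\to W'$ is a contraction with dense range.

By Facts \ref{facts}.(iii) there are a space $Z$, such that $Z^{**}$ has a basis, and a bounded surjection $q:Z^{**}\to W'$ with kernel $Z$. Put
\[
X=\{(z,w)\in Z^{**}\oplus W:\ qz=Jw\},\qquad\pi(z,w)=w.
\]
The map $\pi$ is onto, and its kernel is naturally identified with $Z$. The formula $(\Theta z^*)(z,w)=z(z^*)$ defines an extension operator. Since $Z^*$ has the B.A.P., condition (a) of Proposition \ref{criterion} holds. Moreover, $X^*\approx Z^*\oplus W^*$. By \eqref{duals}, each $X^{(n)}$ with $n\ge1$ is isomorphic to a finite direct sum of spaces from the list $Z^*$, $Z^{**}$, $W$, $W^*$, $W'$, $(W')^*$. Hence it is separable and has the B.C.A.P.

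We verify (b). Apply Facts \ref{facts}.(v) to each of the finite-dimensional spaces $JE_n$. Since $E$ is the algebraic direct sum of the $E_n$, we obtain a linear map $L_0:E\to Z^{**}$ with $qL_0=J|_E$ and
\[
\|L_0e\|\le C\|Je\|\le C2^{-n/10}\|e\|_\infty,\qquad e\in E_n.
\]
The last inequality follows from \eqref{three} and the change of weights. The two terms in \eqref{phi} belong to $E_{n+1}$ and $E_n$, and each has supremum norm at most $1$. Therefore $\|L_0\varphi_g\|\le C2^{-n/10}$ for $g\in G_n$. In view of \eqref{norms}, the map $Le=(L_0e,e)$ satisfies (b).

We verify (c). For $g\in G_n$ the functional $\mu_g$ has norm at most $2^{n/5}$ on $W'$. By \eqref{norms} the series \eqref{Lambda} thus defines a bounded functional $\Lambda'$ on $\mathcal L(W,W')$, and $\Lambda'(JS)=\Lambda(S)$ for $S\in\mathcal L(W)$. Since $J$ has dense range, Lemma \ref{tracelemma}.(iii) implies that $\Lambda'$ vanishes on $\mathcal A(W,W')$.

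Let $K\in\mathcal K(W,X)$, and let $K_0:W\to Z^{**}$ be its first component. Then $K_0$ is approximable, because $Z^{**}$ has the A.P. Since $J\pi K=qK_0$, we get
\[
\Lambda(\pi K)=\Lambda'(qK_0)=0.
\]
Proposition \ref{criterion} shows that $X$ fails the C.A.P.
\end{proof}

\section{Higher duals and bounded approximation in separable duals}\label{higher}

If $X^{(n)}$ fails the A.P., then so do all the higher duals of $X$. For the C.A.P. there is one evident restriction, which comes from the fact that a dual space is complemented in its bidual. The preceding examples show that there are no others.

\begin{thm}\label{pattern}
For a set $S\subset\{0,1,2,\ldots\}$ the following are equivalent.
\begin{itemize}
\item[(i)] There is a Banach space $X$ such that $X^{(n)}$ fails the C.A.P. if and only if $n\in S$.
\item[(ii)] If $n\in S$ and $n\ge1$, then $n+2\in S$.
\end{itemize}
In this case $X$ can be chosen so that all its duals are separable and $X^{(n)}$ has the B.C.A.P. for every $n\notin S$.
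\end{thm}

\begin{proof}
The implication (i) $\Rightarrow$ (ii) follows from \eqref{duals}.

For the converse, say that $X$ \textit{realises} $S$ if it satisfies (i) and the final assertion. The space $\ell^2$ realises the empty set, and direct sums realise finite unions. A set satisfying (ii) is a union of at most three sets among $\{0\}$ and
\[
S_m=\{m,m+2,m+4,\ldots\},\qquad m\ge1.
\]
Theorem \ref{pull} realises $\{0\}$. If $Y$ is the space from Theorem \ref{james}, then $Y^*$ realises $S_1$ and $Y$ realises $S_2$.

Suppose that $U$ realises $S_m$, and choose $Z$ as in Facts \ref{facts}.(iii). Then $Z$, $Z^*$ and $Z^{**}$ are separable and have the B.A.P. Let $n\ge1$. By \eqref{duals}, the space $Z^{(n+2)}$ is isomorphic to the direct sum of either $Z^*$ or $Z^{**}$ with the spaces $U^{(k)}$ for which $1\le k\le n$ and $k\equiv n\pmod 2$. It is therefore separable, it fails the C.A.P. if $n\in S_m$, and it has the B.C.A.P. otherwise. So $Z$ realises $S_{m+2}$, and induction completes the proof.
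\end{proof}

We turn to Grothendieck's second theorem. The proof applies the renorming argument of Figiel and Johnson \cite{FJ} to the bidual constructed in Theorem \ref{james}.

\begin{thm}\label{unbounded}
There is a separable dual Banach space that has the C.A.P., but fails the B.C.A.P.
\end{thm}

\begin{proof}
Let $X=Y^{**}$, where $Y$ is the space from Theorem \ref{james}. Then $X$ fails the C.A.P., while $X^*$ is separable and has the B.C.A.P. Since $X$ is a dual space, there is a contractive projection $P:X^{**}\to X$.

\smallskip

\textit{Claim:} for every $\lambda\ge1$ there is an equivalent norm on $X$ for which $X^*$ fails the B.C.A.P. with constant $\lambda$.

\smallskip

Suppose that the Claim is false for some $\lambda$. Let $F\subset X$ be a finite-dimensional subspace and let $\varepsilon>0$. The equivalent norm
\[
|\xi|=\|\xi\|+\varepsilon^{-1}\|\xi|_F\|,\qquad\xi\in X^*,
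\]
is weak$^*$ lower semicontinuous, so it is dual to an equivalent norm on $X$. Choose a finite set $D\subset B_{X^*}$ whose restrictions to $F$ form an $\varepsilon$-net of $B_{F^*}$. By assumption there is $U\in\mathcal K(X^*)$ such that $|U\xi|\le\lambda|\xi|$ for all $\xi\in X^*$ and $|U\eta-\eta|\le1$ for $\eta\in D$.

For every $\xi\in B_{X^*}$ there is $\eta\in D$ with $|\xi-\eta|\le3$, and hence $|U\xi-\xi|\le3\lambda+4$. In terms of the original norm this gives
\[
\|U\|\le3\lambda+5\qquad\textrm{and}\qquad\|U^*x-x\|\le(3\lambda+4)\varepsilon\|x\|\quad\textrm{for }x\in F.
\]
The compact operator $PU^*|_X$ on $X$ satisfies the same two estimates. As $F$ and $\varepsilon$ were arbitrary, $X$ has the B.C.A.P. This contradiction proves the Claim.

Let $X_k$ be a renorming of $X$ given by the Claim for $\lambda=k$. The space $(\oplus_kX_k^*)_{\ell^2}$ is separable, and it is the dual of $(\oplus_kX_k)_{\ell^2}$. It has the C.A.P., since each summand does and the finite coordinate projections converge to the identity uniformly on compact sets. It fails the B.C.A.P., since every $X_k^*$ is $1$-complemented in it.
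\end{proof}

\section{Concluding examples and problems}\label{quest}

We first record a positive result, which locates the obstruction to duality in the quotient $X^{**}/X$.

\begin{prop}\label{positive}
Suppose that $X^{**}/X$ has the A.P. Then the map $\mathfrak A_X\to\mathfrak A_{X^*}$ induced by taking adjoints is onto. If in addition $X^*$ has the C.A.P., then so does $X$.
\end{prop}

\begin{proof}
Let $q:X^{**}\to X^{**}/X$ be the quotient map and let $U\in\mathcal K(X^*)$. The operator $qU^*|_X$ is approximable, so it is the sum of an absolutely convergent series of finite-rank operators. Lifting the terms by Facts \ref{facts}.(v), we find $F\in\mathcal A(X,X^{**})$ with $qF=qU^*|_X$. Then $R=U^*|_X-F$ belongs to $\mathcal K(X)$, and $U-R^*=F^*|_{X^*}\in\mathcal A(X^*)$. This proves the first assertion.

Suppose that $X$ fails the C.A.P. By the Hahn--Banach theorem and \cite[Proposition 1.e.3]{LT}, there are $x_i\in X$ and $x_i^*\in X^*$ such that
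\[
\sum_i\|x_i\|\,\|x_i^*\|<\infty,\qquad\sum_ix_i^*(x_i)=1,\qquad\sum_ix_i^*(Rx_i)=0\quad\textrm{for }R\in\mathcal K(X).
\]
Taking $R$ of rank one shows that $\sum_ix^*(x_i)x_i^*=0$ for all $x^*\in X^*$. Hence the functional $U\mapsto\sum_i(Ux_i^*)(x_i)$ vanishes on $\mathcal A(X^*)$. It also vanishes on adjoints of compact operators, and so on all of $\mathcal K(X^*)$ by the first part. It is continuous for uniform convergence on compact sets and equals $1$ at the identity. Thus $X^*$ fails the C.A.P.
\end{proof}

The A.P. of $X^{**}/X$ cannot be replaced by the B.C.A.P. here. Indeed, for the space $X=Y^{**}$ of Theorem \ref{james} one has $X^{**}/X\approx(Y^{***}/Y^*)^*\approx W$, which is reflexive and has the metric C.A.P.

\begin{ex}\label{threespace}
Let $A\subset X$ be a closed subspace with the B.A.P., such that $A^\perp$ is complemented in $X^*$. Godefroy and Saphar \cite{GS2} proved that the A.P. then passes from $X/A$ to $X$. Choi and Kim \cite{CK} obtained a version for the C.A.P. under an additional density hypothesis on adjoint operators. That hypothesis cannot be omitted. In the proof of Theorem \ref{czero} the subspace $A$ has the metric A.P., its annihilator is an $\ell^1$-summand of $X^*$, and $X/A=W$ has the metric C.A.P. Nevertheless $X$ fails the C.A.P.
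\end{ex}

\begin{ex}\label{identities}
Let $X$, $A$ and $W$ be as in the proof of Theorem \ref{czero}, and put $\widetilde X=A\oplus_\infty W$. The spaces $X$ and $\widetilde X$ have isometric duals, yet $\widetilde X$ has the metric C.A.P. and $X$ fails the C.A.P. Dixon \cite{Di} showed that $\mathcal K(Z)$ has a bounded left approximate identity if and only if $Z$ has the B.C.A.P. By \cite{GW}, the existence of a bounded right approximate identity in $\mathcal K(Z)$ implies that of a left one. Hence $\mathcal K(\widetilde X)$ and $\mathcal K(X^*)$ have bounded left approximate identities, while $\mathcal K(X)$ has no bounded approximate identity on either side.
\end{ex}

We end with two problems that the construction leaves open.

\begin{qus}
(i) The norm in Theorem \ref{czero} is only equivalent to one inherited from $c_0$. Let $X\subset c_0$ carry the inherited norm, and suppose that $X^*$ has the metric C.A.P. Does $X$ have the C.A.P.?

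(ii) Our proofs use the exponential decay in \eqref{phisup}. Let $U$ be an arbitrary separable reflexive space that fails the A.P. Is there a space $A$, such that $A^*$ has the A.P., for which $A^*\oplus U^*$ has an isomorphic predual failing the C.A.P.?
\end{qus}

\end{document}
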